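\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\wM}{\widetilde M}
\newcommand{\bs}{\backslash}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Borcherds products in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

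\begin{abstract}
We construct Borcherds products for $\Orth(p,q)$ for every $q\ge2$. A weakly holomorphic modular form of weight $2-(p+q)/2$ lifts to an equivariant $(q-2)$-cocycle of complex meromorphic functions on the domain of negative planes. Its divisor is given by Kudla-Millson cycles, and it has an infinite product expansion whose exponents are the Fourier coefficients of the input. We deduce a converse theorem from the injectivity of the Kudla-Millson lift, and show that suitably normalized values at CM points are algebraic.
\end{abstract}

\maketitle

\section{Introduction}

Borcherds \cite{Bo1} attaches to a weakly holomorphic modular form of weight $1-p/2$ a meromorphic modular form on $\Orth(p,2)$ with a special divisor and an infinite product expansion. Bruinier and Funke \cite{BF1} showed that this lift is dual to the Kudla-Millson lift \cite{KM2}. Through this duality, injectivity of the latter implies surjectivity of the former, see \cite{Br,BF2}. The duality and the injectivity results are available for $\Orth(p,q)$. The products, however, have been confined to $q=2$. In general the symmetric space has no complex structure, and the lift of \cite{BF1} is a real differential form. The purpose of this paper is to construct the products for all $q\ge2$. They turn out to be cocycles of meromorphic functions, of degree $q-2$.

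To state the results, let $L$ be an even lattice in a rational quadratic space $(V,Q)$ of signature $(p,q)$, with dual $L^\#$ and $Q(x)=(x,x)/2$. We assume $p\ge1$ and $q\ge3$, and put
\[
m=p+q,\qquad s=q-2.
\]
Let $\Gamma\subset\SO_0(V_\R)$ be a torsion-free congruence subgroup of $\Orth(L)$ acting trivially on $L^\#/L$. Let $D$ be the Grassmannian of negative $q$-planes $E\subset V_\R$, which we orient continuously, and put $X_\Gamma=\Gamma\bs D$. The complex manifold of interest is
\[
\Omega=\{z\in V_\C;\ (z,z)=0,\ (z,\bar z)<0\}.
\]
For $q=2$ it would be the cone over the Hermitian domain. For $q=3$ it is the cone over the period domain of unpolarized hyperk\"ahler manifolds.

As $\Gamma$ does not act properly on $\Omega$, we use the flag space
\[
\wM=\{(z,E)\in\Omega\times D;\ z\in E_\C\},\qquad M=\Gamma\bs\wM .
\]
The fibers of $\wM\to\Omega$ are contractible, and we call them \emph{leaves}. We write $\cO$, $\cM$, $\Div$ for the inverse images of the sheaves of holomorphic functions, meromorphic functions and divisors on $\Omega$. A \emph{meromorphic cocycle} is an element of
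\[
H^s_\Gamma(\Omega,\cM^\times_\Omega)=H^s(M,\cM^\times),
\]
and its divisor is its image in $H^s(M,\Div)$.

Cocycles without zeros and poles can be given as functions on cycles. Let $F^1$ be the ideal of complex differential forms generated by the differentials of the coordinates of $z$. A \emph{holomorphic character} on an open subset of $M$ is a homomorphism $\chi$ from the group of smooth $s$-cycles to $\C^\times$ such that $\chi(\partial b)=\exp\int_b\varpi$ for some closed $(s+1)$-form $\varpi\in F^1$, its \emph{curvature}. It has a class $[\chi]\in H^s(\cO^\times)$. For $s=0$ this would be a non-vanishing holomorphic function.

For $x\in L^\#$ with $Q(x)>0$, consider the hyperplane $H_x=\{z\perp x\}\subset\Omega$ and the cycle $M_x=\{E\perp x\}\subset\wM$. The latter has real codimension $s$ in the preimage of $H_x$, and so defines a class $\cD_x$ of degree $s$ with values in $\Div$. Let
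\[
f(\tau)=\sum_{h\in L^\#/L}\sum_n c(h,n)e(n\tau)\mathfrak e_h,\qquad e(t)=e^{2\pi it},
\]
be weakly holomorphic of weight $2-m/2$ for the dual of the Weil representation $\rho_L$. We abbreviate $c(x)=c(x+L,-Q(x))$. Then $c(-x)=(-1)^qc(x)$, and we put
\begin{equation}\label{eq:div}
\cZ=\sum_{Q(x)>0}c(x)M_x,\qquad
\cD=\sum_{Q(x)>0}c(x)\cD_x\in H^s(M,\Div).
\end{equation}

For the product expansion we suppose that $L=K\oplus(\Z\ell+\Z\ell')$, where $\ell,\ell'$ are isotropic and $(\ell,\ell')=1$. The tube domain of all $Z=X+iY\in K_\C$ with $Q(Y)<0$ embeds into $\Omega$ by $z=\ell'+Z-Q(Z)\ell$. Let $N$ be the space of pairs $(Z,w)$, where $w\subset K_\R$ is a negative $s$-plane orthogonal to $Y$. It is a submanifold of $\wM$ which meets each leaf over the tube domain in a contractible set. Let $N^\circ\subset N$ be the open set where $|Q(Y)|$ exceeds a suitable constant depending on $f$, and where $\R Y\oplus w$ is not orthogonal to any $\lambda\in K^\#$ with $Q(\lambda)>0$ and $c(\lambda)\neq0$. We write $[P_\lambda]$ for the current of integration over the submanifold
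\[
P_\lambda=\{(Z,w)\in N^\circ;\ w\perp\lambda,\ (\lambda,Y)>0\}
\]
of codimension $s$, and $\Gamma_\ell$ for the stabilizer of $\ell$ in $\Gamma$.

\begin{theorem}\label{thm:main}
Let $L$ be any even lattice of signature $(p,q)$, and let $f$ have integral Fourier coefficients. After replacing $f$ by a positive multiple, there is a meromorphic cocycle $\Psi(f)$ with the following properties.
\begin{enumerate}
\item[(i)] The divisor of $\Psi(f)$ is $\cD$.
\item[(ii)] Away from $\cZ$, it is given by a holomorphic character $\Psi^\circ$ with
\[
\log|\Psi^\circ(\sigma)|=-\int_\sigma\Phi(f),
\]
where the $s$-form $\Phi(f)$ is the regularized theta lift \eqref{eq:lifts}.
\item[(iii)] If $L$ splits a hyperbolic plane as above, then in $H^s(\Gamma_\ell\bs N^\circ,\cO^\times)$ we have
\[
[\Psi^\circ]=[W]\cdot\exp\Big(2\sum_{0\ne\lambda\in K^\#}c(\lambda)\log\big(1-e((\lambda,Z))\big)\,[P_\lambda]\Big).
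\]
The series converges as a current, and $W$ is a holomorphic character whose curvature is invariant under all real translations of $Z$.
\end{enumerate}
If $c(0)=0$, which is automatic for odd $q$, then $\Psi(f)$ descends to $\Omega/\C^\times$.
\end{theorem}

For $q=2$ these formulas describe the square of Borcherds' product. There $c(0)$ is the weight and $W$ is the factor given by the Weyl vector. In general, the exponential in (iii) assigns to a generic geodesic $s$-simplex $\sigma$ in a leaf the product
\[
\prod_{(\lambda,Y)>0}\big(1-e((\lambda,Z))\big)^{2c(\lambda)\,(\sigma\cdot P_\lambda)}.
\]
If $q=3$ and $\sigma$ runs from $w$ to $w'$, the exponent is $c(\lambda)(\sgn(\lambda,w')-\sgn(\lambda,w))$.

For $q=3$ the existence statement can be phrased without cohomology. Call $h\in V_\R$ \emph{generic} if $(h,h)=-1$ and $h$ is not orthogonal to a non-zero rational vector. Let $\Omega_h\subset\Omega/\C^\times$ be the open set where $\Re z,\Im z,h$ is an oriented basis of a negative $3$-plane.

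\begin{corollary}\label{cor:three}
Let $q=3$. For a suitable multiple of $f$, there are meromorphic functions $\Psi_{h,h'}$ on $\Omega_h\cap\Omega_{h'}$, indexed by pairs of generic vectors, such that
\begin{gather*}
\Psi_{h,h'}\Psi_{h',h''}=\Psi_{h,h''},\qquad
\Psi_{\gamma h,\gamma h'}(\gamma z)=\Psi_{h,h'}(z)\quad(\gamma\in\Gamma),\\
\operatorname{div}\Psi_{h,h'}=2\sum_{\substack{x\in L^\#,\ Q(x)>0\\ (x,h)<0<(x,h')}}c(x)H_x .
\end{gather*}
\end{corollary}

We also obtain the analogue of the Gross-Kohnen-Zagier theorem of \cite{Bo2}. It lifts the modularity theorem of Kudla and Millson from Betti cohomology to $H^{q-1}(M,\cO^\times)$, which takes the place of the Picard group.

\begin{corollary}
Let $G(h,n)\in H^{q-1}(M,\cO^\times)\otimes\C$ be the image of $\sum\cD_x$, the sum running over all $x\in h+L$ with $Q(x)=n$. Then
\[
\sum_h\sum_{n>0}G(h,n)e(n\tau)\mathfrak e_h
\]
is a cusp form of weight $m/2$ and type $\rho_L$.
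\end{corollary}

\begin{proof}
The weakly holomorphic forms are spanned by those with integral coefficients \cite{McG}. By Theorem~\ref{thm:main}(i) the series pairs to zero with each of them, so \cite[Theorem 3.1]{Bo2} applies.
\end{proof}

A cocycle has a value at a point $z$ once an $s$-cycle for the stabilizer of $z$ is chosen. Let $V=V_0\oplus V_1$ be a rational orthogonal decomposition, where $V_0$ has signature $(n,2)$ with $n\ge1$. Let $D_0,D_1$ be the symmetric spaces, and let $\sigma$ be a compact $s$-cycle on $(\Gamma\cap\SO(V_1))\bs D_1$.

\begin{theorem}\label{thm:cm}
Assume that $c(0)=0$, and that $c(x)=0$ for all positive $x\in V_1\cap L^\#$. There are an integer $k\ge1$ and a constant $C$ of modulus $1$ with the following property. If $z\in D_0$ is a CM point such that $\{z\}\times\sigma$ avoids $\cZ$, then $C\,\Psi^\circ(\{z\}\times\sigma)^k$ lies in an abelian extension of the reflex field of $z$.
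\end{theorem}

There are further special points. Let $F'$ be a quadratic extension of a totally real field $F$, and equip $V=F'$ with a form $\operatorname{tr}_{F/\Q}(\delta\, \mathrm N_{F'/F}(x))$. Suppose that it is negative definite at one real place of $F$, indefinite at $s$ places, and positive definite at the others. The plane at the first place gives a point of $\Omega$ with stabilizer $\Z^s$. It is natural to ask whether the values at such points are algebraic as well. We do not prove this.

The proof of Theorem~\ref{thm:main} starts from the regularized lift of the Kudla-Millson transgression form $\psi$. This lift, and its interpretation as a differential character, are due to Bruinier and Funke \cite{BF1}. It will give the argument of $\Psi^\circ$. The absolute value comes from a Schwartz form $\varphi_0$ of degree $s$, which lives on $\wM$ and not on $D$. The two are tied together by the Cauchy-Riemann equation
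\[
2\pi i\,\psi-d\varphi_0\in F^1
\]
of Proposition~\ref{prop:cr}. We derive it in the formalism of Mathai and Quillen \cite{MQ}, whose relation to the Kudla-Millson forms was established by Garc\'ia \cite{Ga} and Branchereau \cite{Bra}. For Hermitian domains, second transgressions of this kind occur in \cite{BF1,GS}.

Two other constructions served as models. Following Darmon and Vonk \cite{DV}, Darmon, Gehrmann and Lipnowski \cite{DGL} introduced $p$-adic Borcherds products as rigid meromorphic cocycles for $p$-arithmetic orthogonal groups. The cocycles $\Psi(f)$ are Archimedean counterparts of these. The shape of Corollary~\ref{cor:three} is borrowed from the gerbe of the elliptic gamma function \cite{FHRZ}.

\subsection{Surjectivity of the lift}

We call a class $\cD$ as in \eqref{eq:div} a \emph{special divisor} if the integers $c(x)$ depend only on $x+L$ and $Q(x)$, vanish for large $Q(x)$, and satisfy $c(-x)=(-1)^qc(x)$. For $p\ge q$ such a class vanishes only if the cycle $\cZ$ does (Lemma~\ref{lem:nonzero}).

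Let $\Lambda$ be the Kudla-Millson lift from cusp forms of weight $m/2$ to closed $q$-forms on $X_\Gamma$. Its injectivity in general signature was first proved for unimodular lattices \cite{BF2}. Metzler and Zuffetti \cite[Theorem 1.1]{MZ} proved it whenever $L$ splits a hyperbolic plane and a rescaled hyperbolic plane. Theorem~\ref{thm:main} turns this into a converse theorem, as in the case $q=2$.

\begin{theorem}\label{thm:converse}
Assume that $p\ge\max(q,4)$, and that $L$ splits a hyperbolic plane and a rescaled hyperbolic plane. Let $\Psi$ be a meromorphic cocycle with special divisor $\sum c(x)\cD_x$. Then the $c(x)$ form the principal part of a weakly holomorphic form $f$. For some $k\ge1$, the quotient $\Psi^k/\Psi(kf)$ comes from $H^s(M,\cO^\times)$.
\end{theorem}

\begin{proof}
Up to sign, the connecting maps $H^s(\Div)\to H^{s+1}(\cO^\times)\to H^q(\Z)$ send $\cD$ to the class of $\cZ$. Hence this class vanishes on $M$. Let $S$ be the sphere bundle of $E$ over $X_\Gamma$. Then $M$ is homotopy equivalent to an $S^{q-2}$-bundle over $S$, and $H^1(S,\Q)=H^1(X_\Gamma,\Q)=0$ by property (T). The two Gysin sequences show that the class of $\cZ$ on $X_\Gamma$ is a multiple of the class of the Euler form $\mathbf e$ of $E$.

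Choose a weak Maass form $f$ with principal part $(c(x))$ whose image $g$ under the $\xi$-operator is a cusp form \cite[\S3]{BF1}. By \cite[\S\S6--7]{BF1}, the class of $\cZ$ is represented by a non-zero multiple of $\Lambda(g)$, or of its complex conjugate, plus a multiple of $\mathbf e$. So $\Lambda(g)+a\mathbf e$ is exact for some $a\in\C$.

This form is harmonic \cite[Theorem 4.1]{KM1}. It is square integrable by Weil's criterion, as in \cite[Proposition 4.1]{BF2}. In degrees up to and including the real rank $q$, square integrable harmonic forms inject into the cohomology of $X_\Gamma$, see \cite{LS}. Thus $\Lambda(g)+a\mathbf e=0$. By the Siegel-Weil formula, the inner product of the Kudla-Millson theta kernel with $\mathbf e$ is an Eisenstein series, so $\Lambda(g)$ is orthogonal to $\mathbf e$. Therefore $\Lambda(g)=0$, and $g=0$ by \cite{MZ}.

So $f$ is weakly holomorphic. Having negative weight, it is determined by its principal part, and a multiple has integral coefficients by \cite{McG}. The last assertion follows from Theorem~\ref{thm:main}(i).
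\end{proof}

\section{Meromorphic cocycles and special divisors}

Over $\wM$ we use local oriented frames $u_1,\dots,u_q$ of $E$ with
\[
(u_\mu,u_\nu)=-\delta_{\mu\nu},\qquad z=\rho(u_1+iu_2),\quad\rho>0 .
\]
Let $w$ be the span of $u_3,\dots,u_q$. For a linear form $y$ on $E$ we put
\[
y_\mu=y(u_\mu),\qquad y_w=(y_3,\dots,y_q),\qquad \zeta=y(z).
\]
A vector $x\in V_\R$ defines the section $y=(x,\cdot)$ of $E^*$.

Locally $M$ is the product of a complex and a real manifold. By the lemmas of Dolbeault and Poincar\'e, the complex $\cA^\bullet/F^1$ of forms modulo $F^1$ is a fine resolution of $\cO$. So is the analogous complex of currents. As in \cite{CS}, holomorphic characters make up the hypercohomology in degree $s+1$ of
\[
2\pi i\Z\to\cA^0\to\dots\to\cA^s\to\cA^{s+1}/F^1\to\cA^{s+2}/F^1\to\cdots .
\]
Mapping this complex to $2\pi i\Z\to\cA^\bullet/F^1$ gives the class $[\chi]\in H^s(\cO^\times)$.

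Let $x$ be positive. Inside the preimage of $H_x$, the cycle $M_x$ is cut out transversally by $y_w=0$. The Thom class, followed by the map $1\mapsto H_x$, is a morphism $\Z_{M_x}[-s]\to\Div$. The family of all $M_x$ with $c(x)\ne0$ is locally finite, and $(c(x))$ is an invariant section of $\bigoplus\Z_{M_x}$. This defines $\cD$ as a class with support in $|\cZ|$. We observe that $\cD_{tx}=\sgn(t)^s\cD_x$.

\begin{lemma}\label{lem:nonzero}
If $p\ge q$ and $\cZ\neq0$, then $\cD$ has infinite order in $H^s(M,\Div)$.
\end{lemma}

\begin{proof}
Let $M_x$ occur in $\cZ$ with multiplicity $k\neq0$, and let $z\in H_x$ span a rational plane. In $z^\perp$ choose $s$ mutually orthogonal rational anisotropic planes of signature $(1,1)$, such that the projection of $x$ to each of them is positive. This is possible by weak approximation. The planes define a flat $\R^s$ in the leaf over $z$, on which a subgroup $A\cong\Z^s$ of $\Gamma$ acts cocompactly. The flat meets $M_x$ in one point, transversally within the leaf.

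Restrict $\cD$ to $A\bs\R^s$, and apply the $A$-invariant map $\Div_z\to\Z$ which adds the multiplicities of the germs $aH_x$ for $a\in A$. The result is $\pm k\in H^s(A,\Z)=\Z$.
\end{proof}

Near a smooth point of $|\cZ|$ lying on $M_x$, we may write $M=B\times\R^s\times\R^d$. Here $B\subset\Omega$ is a ball on which $\zeta$ is a coordinate, and $y_w$ is the coordinate on $\R^s$ near the origin. Let $\Delta_z$ be the disc $\{z\}\times\{|y_w|\le\delta\}\times\{0\}$.

\begin{lemma}\label{lem:extend}
Let $\chi$ be a holomorphic character on $M\setminus|\cZ|$ with $\log|\chi(\sigma)|=-\int_\sigma\Phi$ for a smooth form $\Phi$. Suppose that near every smooth point of $|\cZ|$ we have
\begin{equation}\label{eq:log}
\int_{\Delta_z}\Phi=-k\log|\zeta|+O(1),
\end{equation}
where $k$ is the multiplicity of $\cZ$. Then $[\chi]$ extends to a meromorphic cocycle with divisor $\cD$.
\end{lemma}

\begin{proof}
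Choose an exact sequence of flabby resolutions of $\cO^\times\to\cM^\times\to\Div$. Lift a cocycle for $\cD$ supported on $|\cZ|$ to a cochain $b$ for $\cM^\times$ supported on $|\cZ|$. Extend a cocycle for $[\chi]$ to a cochain $a$ for $\cO^\times$ on $M$. Then $d(a+b)$ defines a class $o\in H^{s+1}_{|\cZ|}(M,\cO^\times)$. If $o=0$, we can change $a$ along $|\cZ|$ so that $a+b$ is the required cocycle.

We first show that the vanishing of $o$ is a local question. Stratify $|\cZ|$ by the intersections of the $M_x$. The intersection belonging to $n$ independent vectors is locally the product of a complex submanifold of codimension $n$ in $B$ and a submanifold of codimension $ns$ in the leaf. For $n=1$, the local cohomology sheaves of $\cO^\times$ along it therefore vanish in degrees $\le s$. For $n\ge2$ they vanish in degrees $\le ns+1$, by Hartogs' theorem. So it suffices to prove $o=0$ near the smooth points of $|\cZ|$.

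In the local model, $H^s(\cO^\times)$ vanishes on $\{y_w\ne0\}$, because $B$ is a ball. Hence $[\chi]$ is the product of the Thom class of $\{y_w=0\}$ with a unit $g$ on $B\setminus H_x$. By the Thom isomorphism, $o$ is the obstruction to extending $g\zeta^{-k}$ to a unit on $B$.

Apply $\log|\cdot|$, which takes values in the sheaf of smooth functions that are constant along leaves. This sheaf is resolved by the leafwise de Rham complex. Along the leaves we obtain
\[
-\Phi=\log|g|\cdot\vartheta+d\beta .
\]
Here $\vartheta$ is a Thom form supported in $\{|y_w|\le|\zeta|\}$, and $\beta$ is smooth away from $M_x$. Integrate over $\Delta_z$. The integral of $\beta$ over $\partial\Delta_z$ stays bounded as $\zeta\to0$, so \eqref{eq:log} gives $\log|g\zeta^{-k}|=O(1)$. Thus $g\zeta^{-k}$ extends to a unit.
\end{proof}

\section{Schwartz forms on the flag space}

Let $u'_1,\dots,u'_p$ be an orthonormal frame of $E^\perp$, and put
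\[
\omega_{\alpha\mu}=(u'_\alpha,du_\mu),\qquad
R_{\mu\nu}=\sum_\alpha\omega_{\alpha\mu}\wedge\omega_{\alpha\nu}.
\]
We work on the total space of $E^*$ over $\wM$, with its tautological section $y$. Let $\nabla$ be the connection given by orthogonal projection to $E$, and write $\nabla y_\mu=(\nabla y)(u_\mu)$. Then $(\nabla^2y)(u_\nu)=\sum_\mu y_\mu R_{\mu\nu}$. In exterior products we identify $y$ with $\sum y_\mu u_\mu$. We let $\iota_\mu$ be the contraction with $\iota_\mu u_\nu=\delta_{\mu\nu}$, and put $\iota_y=\sum y_\mu\iota_\mu$.

For $\varsigma\in\bigwedge^kE$ we define a $k$-form $T(\varsigma)$, linear in $\varsigma$, by Wick's rule
\begin{equation}\label{eq:wick}
T(1)=e^{-2\pi|y|^2},\qquad
T(u_\mu\wedge\varsigma)=\nabla y_\mu\wedge T(\varsigma)-\frac1{4\pi}\sum_\nu R_{\mu\nu}\wedge T(\iota_\nu\varsigma).
\end{equation}
The basic identity of \cite{MQ} then reads
\begin{equation}\label{eq:dT}
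dT(\varsigma)=T(\nabla\varsigma)-4\pi\,T(y\wedge\varsigma).
\end{equation}
It follows by induction on $k$. Indeed, use any orthonormal frame that is parallel at the given point, and let $\varsigma$ be a monomial in it. By the Bianchi identity, both sides of \eqref{eq:dT} for $u_\mu\wedge\varsigma$ are equal to
\[
\sum_\nu y_\nu R_{\nu\mu}\wedge T(\varsigma)+4\pi\nabla y_\mu\wedge T(y\wedge\varsigma)+\sum_\nu R_{\mu\nu}\wedge T(y\wedge\iota_\nu\varsigma).
\]

With $u_E=u_1\wedge\dots\wedge u_q$ and $u_w=u_3\wedge\dots\wedge u_q$, we put
\[
\varphi=2^{q/2}\,T(u_E),\qquad
\psi=2^{q/2-1}\,T(\iota_yu_E),\qquad
\varphi_0=2^{q/2-2}\,T(u_w).
\]
All three forms have parity $(-1)^q$ in $y$. For a form $\phi$ on $E^*$, let $\phi_v$ be its pullback under $y\mapsto\sqrt v\,y$, and let $\phi(x)$ be its pullback by the section $(x,\cdot)$.

The form $\varphi$ is the Mathai-Quillen Thom form. It is closed, has fiber integral $1$, and $\varphi(0)=\mathbf e$ is the Euler form. Since $2\psi$ is the contraction of $\varphi$ with the radial vector field, we have
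\begin{equation}\label{eq:trans}
v\,\partial_v\varphi_v=d\psi_v .
\end{equation}

\begin{lemma}\label{lem:weight}
In the Weil representation, $e^{-2\pi Q(x)}\varphi(x)$ has weight $m/2$, while $e^{-2\pi Q(x)}\psi(x)$ and $e^{-2\pi Q(x)}\varphi_0(x)$ have weight $m/2-2$.
\end{lemma}

\begin{proof}
For a constant vector $x$ we have $\nabla y_\mu=\sum_\alpha x_\alpha\omega_{\alpha\mu}$, where $x_\alpha=(x,u'_\alpha)$. Hence \eqref{eq:wick} says that $e^{-2\pi Q(x)}T(u_{\mu_1}\wedge\dots\wedge u_{\mu_k})(x)$ is obtained from the standard Gaussian by applying the operators
\[
\frac12\sum_\alpha\Big(x_\alpha-\frac1{2\pi}\frac\partial{\partial x_\alpha}\Big)\omega_{\alpha\mu}
\qquad(\mu=\mu_1,\dots,\mu_k).
\]
The Gaussian has weight $(p-q)/2$. Each operator raises the weight by $1$, and the single factor $y_\mu$ in $\psi$ lowers it by $1$.
\end{proof}

The proof shows that the first form is the Kudla-Millson form. On the total space of $E^*$, we let $F^1$ be the ideal generated by $dz$ and $d\zeta$. It pulls back into the previous $F^1$ under any section for which $\zeta$ is a holomorphic function of $z$.

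\begin{proposition}\label{prop:cr}
The form $\varpi=2\pi i\,\psi-d\varphi_0$ belongs to $F^1$.
\end{proposition}

\begin{proof}
The forms $(u'_\alpha,dz)$ and $(\nabla y)(z)=d\zeta-y(\nabla z)$ lie in $F^1$. By \eqref{eq:wick}, it follows that
\begin{equation}\label{eq:zF}
T(z\wedge\varsigma)\in F^1\qquad\text{for all }\varsigma .
\end{equation}
For $j\ge3$, the component of $\nabla u_j$ orthogonal to $w$ is a combination of $(u_j,dz)\bar z$ and $(u_j,d\bar z)z$. The first has its coefficient in $F^1$, and \eqref{eq:zF} applies to the second. So $T(\nabla u_w)\in F^1$.

Put $t=(y_1+iy_2)\,T((u_1-iu_2)\wedge u_w)$. Modulo multiples of $z$, we have
\begin{align*}
y_1u_1+y_2u_2&\equiv\tfrac12(y_1+iy_2)(u_1-iu_2),\\
y_1u_2-y_2u_1&\equiv\tfrac i2(y_1+iy_2)(u_1-iu_2).
\end{align*}
The first congruence and \eqref{eq:dT} give $dT(u_w)\equiv-2\pi t$ modulo $F^1$. Moreover,
\[
\iota_yu_E=(y_1u_2-y_2u_1)\wedge u_w+u_1\wedge u_2\wedge\iota_yu_w,
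\]
and $u_1\wedge u_2$ is divisible by $z$. So the second congruence gives $T(\iota_yu_E)\equiv\frac i2t$. Altogether,
\[
\varpi\equiv2^{q/2-2}\big(4\pi i\cdot\tfrac i2+2\pi\big)t=0.\qedhere
\]
\end{proof}

Away from the zero section we will also use
\[
\psi_\infty=\int_0^\infty\psi_v\,\frac{dv}v,\qquad
\varphi_{0,\infty}=\int_0^\infty\big(\varphi_{0,v}-1_{v<1}\,\varphi_0(0)\big)\frac{dv}v .
\]
The form $\psi_\infty$ is invariant under dilations. By \eqref{eq:trans}, it satisfies $d\psi_\infty=-\mathbf e$ and has integral $1$ over the sphere in each fiber. Proposition~\ref{prop:cr}, which also applies along the zero section, shows that $2\pi i\psi_\infty-d\varphi_{0,\infty}\in F^1$.

\section{The regularized theta lift}

For $\phi=\psi$ or $\phi=\varphi_0$, and $v=\Im\tau$, the theta series
\[
\Theta(\tau,\phi)=v\sum_{x\in L^\#}\phi_v(x)\,e(Q(x)\tau)\,\mathfrak e_{x+L}
\]
has weight $m/2-2$ and type $\rho_L$ by Lemma~\ref{lem:weight}. Let $\mathcal F_T$ be the standard fundamental domain truncated at $v=T$, and let $\langle\,,\rangle$ be the bilinear pairing on $\C[L^\#/L]$. The regularized integral of \cite{Bo1} is
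\begin{equation}\label{eq:I}
I(f,\phi)=\int_{\mathcal F_1}\langle f,\Theta(\phi)\rangle\,d\mu
+\sum_{x\ne0}c(x)\int_1^\infty\phi_v(x)\,\frac{dv}v .
\end{equation}
We have $c(x)=O(e^{C\sqrt{|Q(x)|}})$, and $c(x)=0$ for large $Q(x)$. Hence the series converges locally uniformly with all derivatives on $M\setminus|\cZ|$. Near any point of $M$, only the finitely many terms with $x\perp E$ are singular.

Let $\xi$ be the real section of $E^*$ with $\xi(z)=1$ and $\xi|_w=0$. We define
\begin{equation}\label{eq:lifts}
\eta(f)=I(f,\psi)+c(0)\,\xi^*\psi_\infty,\qquad
\Phi(f)=I(f,\varphi_0)+c(0)\,\xi^*\varphi_{0,\infty}.
\end{equation}
Both forms are real. The form $\eta(f)$ is pulled back, by means of $\xi/|\xi|$, from the unit sphere bundle $S$ of $E^*$ over $X_\Gamma$.

\begin{proposition}\label{prop:lift}
On $M\setminus|\cZ|$, the form $\eta(f)$ is closed, and $\varpi(f)=2\pi i\,\eta(f)-d\Phi(f)$ lies in $F^1$. The form $\Phi(f)$ satisfies \eqref{eq:log}.
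\end{proposition}

\begin{proof}
By \eqref{eq:trans}, the lowering operator maps the series $\sum\varphi_v(x)e(Q(x)\tau)\mathfrak e_{x+L}$ of weight $m/2$ to $d\Theta(\tau,\psi)$. As in \cite{BF1}, Stokes' theorem on $\mathcal F_T$ gives
\[
dI(f,\psi)=\lim_{T\to\infty}\sum_xc(x)\varphi_T(x)=c(0)\mathbf e
\]
away from $\cZ$. So $d\eta(f)=0$. The second claim follows termwise from Proposition~\ref{prop:cr}.

Along a leaf, the plane of $z$ is constant. Therefore
\[
\varphi_{0,v}=\tfrac12e^{-2\pi v|\zeta|^2/\rho^2}\varphi^w_v,
\]
where $\varphi^w$ is the Thom form of $w^*$. By \eqref{eq:trans} for $w$ and Stokes' theorem, $\int_{\Delta_z}\varphi^w_v(x)=1+O(e^{-\epsilon v})$. The term of $x$ in \eqref{eq:I} thus contributes $-c(x)\log|\zeta|+O(1)$ to $\int_{\Delta_z}\Phi(f)$. Summing over the vectors proportional to $x$ gives \eqref{eq:log}.
\end{proof}

\begin{proposition}\label{prop:periods}
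A positive multiple of $\eta(f)$ has integral periods on $S\setminus|\cZ|$.
\end{proposition}

\begin{proof}
The cycle $\cZ$ has codimension $q$. So the map $H_{q-1}(S\setminus|\cZ|,\Z)\to H_{q-1}(X_\Gamma,\Z)$ is onto, and its kernel is generated by a fiber of $S$ and by small spheres normal to $\cZ$. The period of $\eta(f)$ over a fiber is $c(0)$. Near $\cZ$, the form $\eta(f)$ differs from a finite sum $\sum c(x)\psi_\infty(x)$ by a smooth form, so the periods over normal spheres are integers too. We obtain a homomorphism
\[
\operatorname{per}_L(f):H_{q-1}(X_\Gamma,\Z)\longrightarrow\R/\Z ,
\]
and must show that it has finite order. For this we may shrink $\Gamma$.

Assume first that $p\ge q$ and that $L$ contains a vector with $Q=-1$. Let $r$ be the reflection in this vector, and take $\Gamma$ normal in $\Orth(L)$. Then $r$ acts trivially on $L^\#/L$ and reverses the orientation of $E$. Hence $r^*\eta(f)=-\eta(f)$.

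On the other hand, in degrees below the real rank $q$, the real cohomology of $X_\Gamma$ is represented by $\SO_0(V_\R)$-invariant forms, see \cite[Theorem 1.8]{LS} or \cite{BS}. In these degrees every $\SO(p)\times\SO(q)$-invariant in $\bigwedge^\bullet(\R^p\otimes\R^q)$ is $\Orth(p)\times\Orth(q)$-invariant, since no determinant can occur. So $r$ acts trivially on $H_{q-1}(X_\Gamma,\Q)$. It follows that $2\operatorname{per}_L(f)$ has finite order.

For general $L$ we adapt the embedding trick of \cite[\S8]{Bo1}. Let $A$ be a positive definite even unimodular lattice, and let $f'$ be an input form for $L\oplus A$. We claim that
\begin{equation}\label{eq:pull}
\operatorname{per}_L(f'\theta_A)\ \text{ is the pullback of }\ \operatorname{per}_{L\oplus A}(f').
\end{equation}
Choose $b\in A_\R$ not orthogonal to any non-zero vector of $A$. For small $\epsilon>0$, let $j_\epsilon$ send $(E,\xi)\in S$ to the plane $\{u+\epsilon\xi(u)b;\ u\in E\}$, equipped with the ray of $\xi$. If we identify this plane with $E$, the section attached to $x_1+x_2\in L^\#\oplus A$ becomes $(x_1,\cdot)+\epsilon(x_2,b)\xi$.

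Let $\epsilon\to0$ in $j_\epsilon^*\eta(f')$. The integral over $\mathcal F_1$ and the terms with $x_1\ne0$ tend to $I(f'\theta_A,\psi)$. The finitely many terms with $x_1=0$ have coefficient zero if $q$ is odd. If $q$ is even, each of them tends to $c'(x_2)\,\xi^*\psi_\infty$, and these coefficients add up to the constant term of $f'\theta_A$. So $j_\epsilon^*\eta(f')\to\eta(f'\theta_A)$ uniformly on any compact cycle in general position. This proves \eqref{eq:pull}.

The Niemeier lattices with root systems $E_8^3$ and $A_1^{24}$ have theta series with difference $672\Delta$. We apply \eqref{eq:pull} to both of them with $f'=f/\Delta$. This reduces the assertion for $L$ to the assertion for the two lattices $L\oplus A$. Each $A$ represents all non-negative integers, so $L\oplus A$ represents $-1$. After repeating this step often enough, we also have $p\ge q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
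Replace $f$ by a multiple as in Proposition~\ref{prop:periods}. By \cite{CS}, there is a homomorphism $a$ from the $s$-cycles on $S\setminus|\cZ|$ to $\R/\Z$ with $a(\partial b)=\int_b\eta(f)$. We pull it back to $M\setminus|\cZ|$ and put
\[
\Psi^\circ(\sigma)=\exp\Big(2\pi i\,a(\sigma)-\int_\sigma\Phi(f)\Big).
\]
By Proposition~\ref{prop:lift}, this is a holomorphic character with curvature $\varpi(f)$, and Lemma~\ref{lem:extend} yields $\Psi(f)$. If $c(0)=0$, we can choose $a$ on $X_\Gamma\setminus|\cZ|$. The whole construction then takes place over $\Omega/\C^\times$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
The vectors $\Re z,\Im z,h$ span a negative $3$-plane if and only if no non-zero real $x\perp h$ with $Q(x)\le0$ is orthogonal to $z$. So $\Omega_h$ is a component of the complement of a compact family of hyperplane sections in the projective quadric. In particular it is Stein. It is also contractible, since it fibers over $\{E\in D;\ h\in E\}$ with open hemispheres as fibers. Hence $H^1(\Omega_h,\cO^\times)=0$.

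View $\Psi(f)$ as an equivariant $\cM^\times$-torsor. The section $z\mapsto(z,\langle\Re z,\Im z,h\rangle)$ over $\Omega_h$ avoids $\cZ$. Along it, the torsor is induced from the $\cO^\times$-torsor $[\Psi^\circ]$, and we choose a trivialization $t_h$ of the latter. Since $\Gamma$ acts freely on generic vectors, the $t_h$ can be chosen equivariantly. The quotients $t_{h'}/t_h$ then satisfy the two functional equations.

Their divisors are the transition cocycle of the torsor $\cD$. If $z\in H_x$, the two sections lie on different sides of $M_x$ in the leaf over $z$ exactly when $(x,h)$ and $(x,h')$ have opposite signs. So the divisor is
\[
\pm\sum_{Q(x)>0}\tfrac12c(x)\big(\sgn(x,h')-\sgn(x,h)\big)H_x ,
\]
with a sign that does not depend on $h,h'$. We invert all the functions if necessary, and combine the terms of $x$ and $-x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
The function $F(z)=\Psi^\circ(\{z\}\times\sigma)$ is defined outside a locally finite union of special divisors of $D_0$. It is holomorphic because $\varpi(f)\in F^1$. On $D_0\times D_1$ we have
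\[
\varphi_0(x_0+x_1)=\tfrac12e^{-2\pi(y_1^2+y_2^2)}\varphi^w(x_1).
\]
View $f$ as a form for the sublattice $(L\cap V_0)\oplus(L\cap V_1)$. The period $\Theta_\sigma$ over $\sigma$ of the theta series of $\varphi^w$ is a holomorphic modular form whose coefficients are intersection numbers \cite{KM2}. Its contraction with $f$ is a weakly holomorphic form $f_0$ of weight $1-n/2$ for $L\cap V_0$, with rational coefficients. Our hypotheses imply that the coefficient of $f_0$ of index $(0,0)$ vanishes.

By Theorem~\ref{thm:main}(ii), $-2\log|F|$ is the classical regularized theta lift of $f_0$. By \cite[Theorem A]{HM}, there are an integer $k\ge1$ and a rational function $F_0$ on the canonical model over $\Q$ of the Shimura variety of $V_0$ such that $|F|^k=|F_0|$ on $D_0$. Hence $CF^k=F_0$ with $|C|=1$. The theorem follows from the reciprocity law for canonical models.
\end{proof}

\section{The product expansion}

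We now prove Theorem~\ref{thm:main}(iii). For $X\in K_\R$, let $T_X$ be the Eichler transformation which fixes $\ell$ and satisfies
\[
T_X\lambda=\lambda-(\lambda,X)\ell\quad(\lambda\in K_\R),\qquad
T_X\ell'=\ell'+X-Q(X)\ell .
\]
Put $\rho^2=-2Q(Y)$. We embed $N$ into $\wM$ by taking
\[
u_1=T_X(\ell'/\rho-\rho\ell/2),\qquad u_2=T_XY/\rho,
\]
and letting $u_3,\dots,u_q$ span $T_Xw$. For the section attached to $\lambda+a\ell$, with $a\in\R$, we have
\[
\zeta=a+(\lambda,Z),\qquad y_1=\frac{a+(\lambda,X)}\rho,\qquad y_2=\frac{(\lambda,Y)}\rho ,
\]
and $y_w$ is the restriction of $(\lambda,\cdot)$ to $w$. We coorient $P_\lambda$ by $y_w$, and write $r^2=y_2^2+|y_w|^2$.

If $x\perp E$ and $(x,\ell)\neq0$, then $Q(x)\ge\rho^2/2$. So $N^\circ$ does not meet $\cZ$. On a compact subset of $N^\circ$ we have
\begin{equation}\label{eq:r}
r\gg1,\qquad\|\lambda\|\ll r
\end{equation}
uniformly for all positive multiples $\lambda$ of non-zero vectors $\lambda_0\in K^\#$ with $c(\lambda_0)\ne0$. Here $\|\cdot\|$ is a fixed Euclidean norm. Only such $\lambda$ will occur below.

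We say that a current has \emph{frequency} $\lambda$ if translation of $X$ by $X_0$ multiplies it by $e((\lambda,X_0))$. For $\phi=\psi$, $\varphi_0$ or $\varpi$, the form
\[
\widehat\phi^{\,\lambda}=\int_0^\infty\!\!\int_\R\phi_v(\lambda+a\ell)\,e(-a)\,da\,\frac{dv}v
\]
has frequency $\lambda$.

\begin{lemma}\label{lem:unfold}
On $N^\circ$ we have
\[
\varpi(f)=\varpi_0+2\sum_{0\neq\lambda\in K^\#}c(\lambda)\sum_{n\ge1}\frac1n\,\widehat\varpi^{\,n\lambda},
\]
where $\varpi_0$ has frequency $0$.
\end{lemma}

\begin{proof}
Let $\phi=\psi$ or $\varphi_0$. In $\Theta(\tau,\phi)$, write $x=\lambda+a\ell+b\ell'$ and apply Poisson summation in $a$, with dual variable $n$. The group $\SL_2(\Z)$ then permutes the pairs $(b,n)$. For large $\rho$, the contribution of the pairs $(b,n)\ne(0,0)$ to $I(f,\phi)$ unfolds to the pairs $(0,n)$. This is \cite[Theorem 7.1]{Bo1}, applied to the coefficients of $\phi$ with respect to the $\omega_{\alpha\mu}$.

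The terms with $(b,n)=(0,0)$ or $\lambda=0$ have frequency $0$. The others are
\[
c(\lambda)\int_0^\infty\!\!\int_\R\phi_v(\lambda+a\ell)\,e(-na)\,da\,\frac{dv}v .
\]
For $n>0$, a change of variables turns this into $c(\lambda)\widehat\phi^{\,n\lambda}/n$. By parity, $(-\lambda,-n)$ contributes the same as $(\lambda,n)$.
\end{proof}

The forms $\widehat\varpi^{\,\lambda}$ are combinations of Bessel functions. We do not evaluate them. Instead we deform them, within $F^1$, until they are concentrated on $P_\lambda$.

\begin{proposition}\label{prop:deform}
There is a form $\beta^\lambda\in F^1$ of frequency $\lambda$, with locally integrable coefficients, such that
\[
\widehat\varpi^{\,\lambda}=d\Big(\beta^\lambda-e((\lambda,Z))\,[P_\lambda]\Big).
\]
On compact subsets of $N^\circ$ we have $|\beta^\lambda|\ll e^{-\pi\rho r/2}\,|y_w|^{1-s}$, uniformly in $\lambda$.
\end{proposition}

\begin{proof}
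For $t\ge1$, replace the section $y$ by $y^t=(y_1,y_2,ty_w)$ in the definition of $\widehat\varpi^{\,\lambda}$. We regard $t$ as a variable, and obtain a form
\[
\widehat\varpi_t+dt\wedge b_t
\]
on $N^\circ\times[1,\infty)$. Since $z$ and $\zeta$ do not depend on $t$, Proposition~\ref{prop:cr} gives $b_t\in F^1$.

The integrand is $e^{-2\pi v|y^t|^2}$ times a polynomial in $\sqrt v\,y^t$ and $\sqrt v\,\nabla y^t$. Put $r_t^2=y_2^2+t^2|y_w|^2$. The integral over $a$ is Gaussian, and produces powers of $\sqrt v$ multiplied by
\[
\exp\big(-2\pi vr_t^2-\pi\rho^2/2v\big).
\]
This decays rapidly at both ends of the $v$-axis. Since $d\varpi_v=2\pi i\,v\partial_v\varphi_v$, our form is closed. Therefore $\partial_t\widehat\varpi_t=db_t$.

The maximum of the exponential is $e^{-2\pi\rho r_t}$. In view of \eqref{eq:r}, the integral over $v$ is $O(e^{-\pi\rho r_t})$, even after multiplication by a polynomial in $\lambda$ and $r_t$. For $j\ge3$ we have
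\[
\nabla y^t_j=t\,dy_j+y_j\,dt+(\text{terms linear in }y^t),
\]
and each of these $s$ one-forms occurs at most once in a monomial. It follows that
\[
|b_t|\ll|y_w|\,t^{s-1}e^{-\pi\rho r_t}.
\]
Since $2r_t\ge r+t|y_w|$, the form $\beta^\lambda=-\int_1^\infty b_t\,dt$ satisfies the stated bound.

Now fix $X$, $\rho$ and the space $\R Y\oplus w$, and let $Y$ vary over the $s$-sphere of radius $\rho$ in that space. Then $r$ is constant, and $|y_w|=r\sin\theta$ for the polar angle $\theta$. So $|y_w|^{1-s}$ is locally integrable, uniformly in $\lambda$. We obtain
\[
\widehat\varpi^{\,\lambda}=d\beta^\lambda+\lim_{t\to\infty}\widehat\varpi_t .
\]

It remains to find the limit, which we do for $\psi$ and $\varphi_0$ separately. A monomial with fewer than $s$ factors $t\,dy_j$ has local $L^1$-norm $O(1/t)$. The other monomials converge to their integral over $ty_w\in\R^s$, multiplied by the current of $\{y_w=0\}$. In that integral the terms odd in $y_w$ drop out, and $\int e^{-2\pi|y_w|^2}dy_w=2^{1-q/2}$. So the limit is obtained by replacing $\psi$ and $\varphi_0$ by
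\[
\big(y_1\,dy_2-y_2\,dy_1+(y_1^2+y_2^2)\vartheta\big)e^{-2\pi(y_1^2+y_2^2)}
\qquad\text{and}\qquad
\tfrac12e^{-2\pi(y_1^2+y_2^2)} .
\]
Here $\vartheta$ is the connection form of the plane of $z$.

We integrate these two forms over $v$ first, as tempered distributions in $a$. Terms independent of $a$ do not affect the Fourier transform at $1$. Up to such terms, the results are $\frac1{2\pi}d\arg\zeta$ and $-\log|\zeta|$. Thus $\varpi$ is replaced by $d\zeta/\zeta$, and by the residue theorem
\[
\int_\R\frac{d(\lambda,Z)}{a+(\lambda,Z)}\,e(-a)\,da=
\begin{cases}
-d\,e((\lambda,Z))&\text{if }(\lambda,Y)>0,\\
0&\text{if }(\lambda,Y)<0 .
\end{cases}
\]
Since $r>0$, the function $(\lambda,Y)$ has no zeros on $\{y_w=0\}$, and $P_\lambda$ is closed. Hence $\widehat\varpi_t$ tends to $-d\big(e((\lambda,Z))[P_\lambda]\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $\partial_\lambda$ be the vector field on $N^\circ$ which translates $X$ by the projection of $\lambda$ to $\R Y\oplus w$. On currents of frequency $\lambda$, its Lie derivative $\mathcal L$ is the sum of $-2\pi ir^2$ and a nilpotent operator of order zero. So $h^\lambda=\iota_{\partial_\lambda}\mathcal L^{-1}$ is an operator of order zero with
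\[
dh^\lambda+h^\lambda d=1 .
\]
By \eqref{eq:r}, its coefficients grow at most polynomially in $\lambda$. The families $h^\lambda$ and $\beta^\lambda$ are equivariant under $\Gamma_\ell$. Therefore
\[
B=2\sum_{\lambda\neq0}c(\lambda)\sum_{n\ge1}\frac1n\,h^{n\lambda}\widehat\varpi^{\,n\lambda}
\]
is a smooth form on $\Gamma_\ell\bs N^\circ$, and $dB=\varpi(f)-\varpi_0$ by Lemma~\ref{lem:unfold}. We put
\[
W(\sigma)=\Psi^\circ(\sigma)\exp\Big(-\int_\sigma B\Big).
\]
Its curvature $\varpi_0$ is the constant Fourier coefficient of $\varpi(f)$, and hence lies in $F^1$. So $W$ is a holomorphic character of the required kind, and $[\Psi^\circ]=[W]\exp[B]$ with $[B]\in H^s(\Gamma_\ell\bs N^\circ,\cO)$.

Put $\gamma^\lambda=\beta^\lambda-e((\lambda,Z))[P_\lambda]$. Proposition~\ref{prop:deform} gives
\[
h^\lambda\widehat\varpi^{\,\lambda}=-e((\lambda,Z))[P_\lambda]+\beta^\lambda-d\,h^\lambda\gamma^\lambda .
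\]
On $P_\lambda$ we have $|e((\lambda,Z))|=e^{-2\pi\rho r}$. Moreover $c(\lambda)=O(e^{Cr})$ with $C$ depending only on $f$, because $-2Q(\lambda)\le r^2$. Together with the bound for $\beta^\lambda$, this shows that for large $\rho$ each of the three terms can be summed separately as a current. Modulo $F^1$ and exact currents on $\Gamma_\ell\bs N^\circ$, we conclude that
\[
B\equiv-2\sum_{\lambda\neq0}c(\lambda)\sum_{n\ge1}\frac{e(n(\lambda,Z))}n\,[P_\lambda]
=2\sum_{\lambda\neq0}c(\lambda)\log\big(1-e((\lambda,Z))\big)[P_\lambda].\qedhere
\]
\end{proof}

\begin{thebibliography}{FHRZ}

\bibitem[BS]{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, arXiv:2308.06517.

\bibitem[Bo1]{Bo1} R. E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem[Bo2]{Bo2} R. E. Borcherds, \emph{The Gross-Kohnen-Zagier theorem in higher dimensions}, Duke Math. J. \textbf{97} (1999), 219--233.

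\bibitem[Bra]{Bra} R. Branchereau, \emph{The Kudla-Millson form via the Mathai-Quillen formalism}, Canad. J. Math. \textbf{76} (2024).

\bibitem[Br]{Br} J. H. Bruinier, \emph{Borcherds products on $\Orth(2,l)$ and Chern classes of Heegner divisors}, Lecture Notes in Math. \textbf{1780}, Springer (2002).

\bibitem[BF1]{BF1} J. H. Bruinier and J. Funke, \emph{On two geometric theta lifts}, Duke Math. J. \textbf{125} (2004), 45--90.

\bibitem[BF2]{BF2} J. H. Bruinier and J. Funke, \emph{On the injectivity of the Kudla-Millson lift and surjectivity of the Borcherds lift}, arXiv:math/0606178.

\bibitem[CS]{CS} J. Cheeger and J. Simons, \emph{Differential characters and geometric invariants}, Lecture Notes in Math. \textbf{1167}, Springer (1985), 50--80.

\bibitem[DGL]{DGL} H. Darmon, L. Gehrmann and M. Lipnowski, \emph{Rigid meromorphic cocycles for orthogonal groups}, arXiv:2308.14433.

\bibitem[DV]{DV} H. Darmon and J. Vonk, \emph{Singular moduli for real quadratic fields: a rigid analytic approach}, Duke Math. J. \textbf{170} (2021), 23--93.

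\bibitem[FHRZ]{FHRZ} G. Felder, A. Henriques, C. Rossi and C. Zhu, \emph{A gerbe for the elliptic gamma function}, Duke Math. J. \textbf{141} (2008), 1--74.

\bibitem[Ga]{Ga} L. Garc\'ia, \emph{Superconnections, theta series, and period domains}, Adv. Math. \textbf{329} (2018), 555--589.

\bibitem[GS]{GS} L. Garc\'ia and S. Sankaran, \emph{Green forms and the arithmetic Siegel-Weil formula}, Invent. Math. \textbf{215} (2019), 863--975.

\bibitem[HM]{HM} B. Howard and K. Madapusi Pera, \emph{Arithmetic of Borcherds products}, Ast\'erisque \textbf{421} (2020), 187--297.

\bibitem[KM1]{KM1} S. Kudla and J. Millson, \emph{Tubes, cohomology with growth conditions and an application to the theta correspondence}, Canad. J. Math. \textbf{40} (1988), 1--37.

\bibitem[KM2]{KM2} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES \textbf{71} (1990), 121--172.

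\bibitem[LS]{LS} J.-S. Li and B. Sun, \emph{Low degree cohomologies of congruence groups}, Sci. China Math. \textbf{62} (2019), arXiv:1901.00719.

\bibitem[MQ]{MQ} V. Mathai and D. Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology \textbf{25} (1986), 85--110.

\bibitem[McG]{McG} W. J. McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. \textbf{326} (2003), 105--122.

\bibitem[MZ]{MZ} I. Metzler and R. Zuffetti, \emph{Injectivity of the genus 1 Kudla-Millson lift on locally symmetric spaces}, arXiv:2312.00572.

\end{thebibliography}
\end{document}
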